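\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{mainC}{Corollary C}
\newtheorem*{mainD}{Corollary D}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\unif}{unif}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Non-amenability and harmonic functions on Cartan--Hadamard manifolds of bounded curvature}

\textbf{Abstract.}
We show that the Schoen--Yau conjecture on bounded harmonic functions fails for Cartan--Hadamard manifolds of bounded curvature. In every dimension $n\geq3$ there is such a manifold which is non-amenable and whose positive harmonic functions are all constant. For $n\geq5$ its Ricci curvature lies between two negative constants. Its sectional curvature is at most $-1/(r^2\log r)$ near infinity, and this is sharp: with any constant larger than $1$ in the numerator, the Dirichlet problem at infinity is solvable. \\

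\textbf{Mathematics subject classification (2020):} Primary 53C21, 31C12; Secondary 58J32, 58J65 \\

\textbf{Key words:} Sobolev inequalities, non-amenability, Liouville property, Dirichlet problem at infinity.

\section{Introduction}

A \emph{Cartan--Hadamard manifold} is a complete simply connected Riemannian manifold $M$ of sectional curvature $K\leq0$. We fix $o\in M$ and write $r=d(o,\cdot)$ and $B_R=\{r<R\}$. For a weight $\varrho(t)=(1+t)^a$ with $a\geq0$, we say that $M$ satisfies $(S_{1,1}^\varrho)$ if there is $C>0$ such that
$$\int_M|u|\leq C\int_M|\nabla u|\,\varrho(r)$$
for all $u\in W^{1,1}(M)$ of bounded support. When $a=0$ we write $(S_{1,1})$. Suppose that the curvature of $M$ is bounded. By a theorem of Koivisto \cite[Theorem A]{Koi}, $(S^\varrho_{1,1})$ is then equivalent to the vanishing of the fundamental class in the controlled coarse homology of Nowak and \v{S}pakula \cite{NS}. In particular, $(S_{1,1})$ says that $M$ is \emph{non-amenable}. By the inequalities of Cheeger and Buser \cite{Bus}, it also says that the bottom of the spectrum $\lambda_1(M)$ is positive. For $1<p<\infty$, the \emph{Dirichlet problem at infinity} for the $p$-Laplacian is \emph{solvable} if every continuous function on the sphere at infinity $\partial M$ extends continuously to a $p$-harmonic function on $M$.

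Does $(S_{1,1})$ produce bounded harmonic functions? Schoen and Yau conjectured that a manifold of bounded geometry with $\lambda_1>0$ has a non-constant one; see \cite{Yau}. This is true for Cartan--Hadamard manifolds of pinched negative curvature \cite{And,Sul}, under pointwise pinching \cite{Che}, and for regular covers of compact manifolds \cite{LS}. It is also true for Gromov hyperbolic Cartan--Hadamard manifolds \cite{Anc90,Cao}. The extension of this last result to $p$-harmonic functions on metric measure spaces \cite{HLV} is the main analytic application of $(S_{1,1})$ in \cite[Theorem F]{Koi}. For general manifolds the conjecture was disproved by Benjamini and Cao \cite{BC}, with no control on the sign of the curvature; see \cite{BK} for graphs. To our knowledge the case $K\leq0$ has remained open, even when the Ricci curvature is pinched between two negative constants. Our main result settles it.

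\begin{mainA}
For every $n\geq3$ there are an $n$-dimensional Cartan--Hadamard manifold $M$ and constants $C,c>0$ such that
\begin{enumerate}
\item[(1)] $-C\leq K<0$, and $K\leq-1/(r^2\log r)$ outside a compact set;
\item[(2)] $M$ satisfies $(S_{1,1})$, and if $n\geq5$ then $\Ric\leq-c$;
\item[(3)] every positive harmonic function on $M$, and hence every bounded one, is constant.
\end{enumerate}
\end{mainA}

There is no such surface, since a Cartan--Hadamard surface satisfying $(S_{1,1})$ is conformally a disc. We do not decide whether the Ricci bound can be achieved in dimensions $3$ and $4$. Our second result shows that the upper bound in (1) cannot be improved by any constant factor. It also gives an analytic use for the weighted inequalities.

\begin{mainB}
Let $M$ be a Cartan--Hadamard manifold of bounded curvature. The Dirichlet problem at infinity for the $p$-Laplacian is solvable for every $1<p<\infty$ in each of the following cases:
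\begin{enumerate}
\item[(1)] $M$ satisfies $(S_{1,1})$, and $K\leq-c/(r^2\log r)$ outside a compact set for some $c>1$;
\item[(2)] $M$ satisfies $(S^\varrho_{1,1})$ with $\varrho(t)=(1+t)^a$ and $0\leq a<1$, and $K\leq-\alpha(\alpha-1)/r^2$ outside a compact set for some $\alpha>(1+a)/(1-a)$.
\end{enumerate}
\end{mainB}

For comparison, the criteria of \cite{Hsu,HV} assume no Sobolev inequality, but need $\alpha>2$ when the lower curvature bound is a constant. In \cite{CHR}, the upper bound of (1) is paired with a lower bound of almost quadratic decay. Theorems A and B together identify the critical constant.

\begin{mainC}
Let $n\geq3$ and $c>0$. Let $\mathcal M$ be the class of non-amenable $n$-dimensional Cartan--Hadamard manifolds of bounded curvature with $K\leq-c/(r^2\log r)$ outside a compact set. The following are equivalent:
\begin{enumerate}
\item[(1)] $c>1$;
\item[(2)] the Dirichlet problem at infinity for the Laplacian is solvable on every $M\in\mathcal M$;
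\item[(3)] every $M\in\mathcal M$ has a non-constant positive harmonic function.
\end{enumerate}
\end{mainC}
\begin{proof}
Theorem B gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is clear. If $c\leq1$, the manifold of Theorem A belongs to $\mathcal M$.
\end{proof}

Among rotationally symmetric manifolds of dimension $n\geq3$, any $c>1/2$ already gives non-constant bounded harmonic functions \cite{Mar}. The next corollary shows that Gromov hyperbolicity in \cite[Theorem F]{Koi} cannot be weakened to \emph{visibility}, the property that any two points of $\partial M$ are joined by a geodesic.

\begin{mainD}
For every $n\geq3$ there is a non-amenable $n$-dimensional visibility manifold of bounded curvature whose Martin boundary is a single point.
\end{mainD}
\begin{proof}
A Cartan--Hadamard manifold with $K\leq-k(r)\leq0$ and $\int^\infty tk(t)\,dt=\infty$ is a visibility manifold; see \cite[Section 5]{EO}. This applies to the manifold of Theorem A, all of whose Martin kernels are constant.
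\end{proof}

The manifold in Theorem A is built from the inside out. Each step takes two points $p,q$ and adds an annulus which forces $u(p)\leq C_*u(q)$ for all positive harmonic functions $u$, where $C_*$ depends only on $n$. In this annulus one circle direction grows like $t\log t$, while the other directions grow exponentially and secure $(S_{1,1})$. A small bump in the exponential rate travels round the circle. It gathers Brownian paths so closely that their two-dimensional projections cross, and crossing paths give a Harnack inequality along the circle.

Steering Brownian motion by a convex warping function is an idea of Ancona \cite{Anc94} and Borb\'ely \cite{Bor}. Their examples have unbounded curvature and many bounded harmonic functions \cite{ATU}. The slow change of cross-section in Lemma \ref{funnel} is a device of Farrell and Jones \cite{FJ}. The use of crossing paths is classical in the plane; compare \cite{BCG}. Theorem B refines the energy comparison of \cite{Che,HLV} by an iteration of De Giorgi type.

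\section{Tools of warped products and harmonic measure}\label{tools}

In Sections \ref{tools} and \ref{cyl} we let $n\geq3$, $m=n-2$ and $\Sigma=S^{n-1}$.

We first recall two formulas; see \cite[Section 7]{BO}. On a surface $Z$ with metric $dt^2+f(t)^2ds^2$, the Hessian of a function $\phi$ in the frame $e_1=\partial_t$, $e_2=f^{-1}\partial_s$ is
\begin{equation}\label{hess}
\Hess\phi=\begin{pmatrix}e_1e_1\phi&e_1e_2\phi\\ e_1e_2\phi&e_2e_2\phi+(f'/f)e_1\phi\end{pmatrix}.
\end{equation}
Let $H_1,\dots,H_m$ be positive functions on $Z$. The curvature operator of $dt^2+f^2ds^2+\sum H_i^2dy_i^2$ preserves the subspaces $\Lambda^2TZ$, $TZ\wedge\partial_{y_i}$ and $\R\,\partial_{y_i}\wedge\partial_{y_j}$, because the reflections in the variables $y_i$ are isometries. On these subspaces it is given by the negatives of
\begin{equation}\label{blocks}
\frac{f''}{f},\qquad\frac{\Hess H_i}{H_i},\qquad\frac{\langle\nabla H_i,\nabla H_j\rangle}{H_iH_j}.
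\end{equation}

A \emph{polar metric} is a smooth metric on $\R^n$ which is hyperbolic near the origin $o$ and has the form $dr^2+g_r$ on $(0,\infty)\times\Sigma$. It is complete, and $r=d(o,\cdot)$. It is a \emph{funnel beyond $R$} if $g_r=e^{2r}\gamma$ for $r\geq R$, for some metric $\gamma$ on $\Sigma$. It is \emph{almost hyperbolic} on a set if $-2\leq K\leq-1/2$ and $\Delta r\geq1$ there.

\begin{lemma}\label{funnel}
Let $\gamma$ and $\hat\gamma$ be metrics on $\Sigma$.
\begin{enumerate}
\item[(1)] There are $\ell>0$ and a smooth path of metrics $\gamma(t)$, equal to $\gamma$ for $t\leq0$ and to $\hat\gamma$ for $t\geq\ell$, such that $dr^2+e^{2r}\gamma(r-r')$ is almost hyperbolic on $\{r\geq r'\}$ for all large $r'$.
\item[(2)] Let $g$ be a polar metric such that $e^{-2r}g_r-\gamma$ and its derivatives of order at most two tend to $0$ as $r\to\infty$. For all large $r'$, we can change $g$ on $\{r\geq r'\}$ so that it is almost hyperbolic there and is a funnel beyond $r'+1$.
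\end{enumerate}
\end{lemma}
\begin{proof}
Consider $dr^2+e^{2r}\gamma_r$, where in a fixed finite atlas $\gamma_r$ is uniformly positive definite and has uniformly bounded derivatives of order at most two. Near a point $(r_1,\xi_1)$ use the coordinates $t=r-r_1$ and $e^{r_1}(\xi-\xi_1)$. At that point, the $2$-jet of the metric differs from that of the hyperbolic metric $dt^2+e^{2t}\gamma_{r_1}(\xi_1)$ by
$$O\big(e^{-r_1}+|\partial_r\gamma_r|+|\partial_r^2\gamma_r|\big).$$
For (1), traverse the segment from $\gamma$ to $\hat\gamma$ slowly enough. For (2), multiply $e^{-2r}g_r-\gamma$ by a fixed cut-off function of $r-r'$.
\end{proof}

\begin{lemma}\label{poisson}
Let $g$ be a polar metric with $K\leq0$ and $g_r=e^{2r}\gamma$ for $r\geq R$, and let $p\in B_R$. The harmonic measures of the balls $B_r$, $r\geq R+1$, seen from $p$, have densities with respect to $\vol_\gamma$ which form a relatively compact subset of $C(\Sigma)$.
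\end{lemma}
\begin{proof}
The Green functions $G_r$ of $B_r$ with pole $p$ increase to the Green function of the manifold, which is finite since $n\geq3$ and $K\leq0$. Hence the functions $G_r(R,\cdot)$ are bounded in every Sobolev space on $\Sigma$.

Expand $G_r(t,\cdot)$, $R\leq t\leq r$, in eigenfunctions of $\gamma$, with eigenvalues $0=\lambda_0<\lambda_1\leq\cdots$. The $j$th coefficient is its value at $R$ times the solution $w_j$ of
$$w''+(n-1)w'=\lambda_je^{-2t}w,\qquad w(R)=1,\quad w(r)=0.$$
By the maximum principle $0\leq w_j\leq w_0$, so $0\leq-w_j'(r)\leq-w_0'(r)\leq Ce^{-(n-1)r}$. The density in question is $-e^{(n-1)r}\partial_tG_r(r,\cdot)$. It is therefore bounded in every Sobolev space as well.
\end{proof}

We shall place harmonic measures along the circles of the solid torus
$$\T=(\R/\Z)\times[-3,3]^m,$$
with coordinates $(s,y)$. Put $I=(0,1/100)$ and $D=(-1,1)^m$.

\begin{definition}
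A flanked density is a function $0\leq\beta\in C_c^\infty(I\times D)$ together with probability densities $a_-,a_+\in C^\infty_c(I)$, such that $s_-<s<s_+$ whenever $s_\pm\in\operatorname{supp}a_\pm$ and $(s,y)\in\operatorname{supp}\beta$. Its flanks are
$$\beta^\pm(s,y)=a_\pm(s)\int\beta(s',y)\,ds'.$$
We identify $\beta$ and $\beta^\pm$ with measures by means of $ds\,dy$.
\end{definition}

\begin{lemma}\label{boxes}
Let $\nu,\nu'$ be probability measures on $\Sigma$ with continuous densities. There are an embedding $\T\subset\Sigma$ and flanked densities $\beta_1,\beta_2$ such that
$$\nu\leq\beta_1+\beta_2+2\nu'\qquad\text{and}\qquad\beta_1^\pm,\ \beta_2^\pm\leq16\nu'.$$
\end{lemma}
\begin{proof}
A \emph{box} is a product of non-degenerate compact intervals, and $\unif(P)$ denotes the uniform probability measure on a box $P$. We use two facts.

(a) If $h\geq0$ is continuous on an open subset of $\R^{n-1}$ and $0<\kappa<\int h$, then for all large $N$ there are disjoint boxes $P_1,\dots,P_N\subset\{h>0\}$ with $(\kappa/N)\sum\unif(P_j)\leq h$. To see this, slice the boxes of a lower Riemann sum.

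(b) In a connected oriented manifold of dimension at least two, consider two orientation preserving embeddings of a finite disjoint union of boxes of full dimension. They differ by a compactly supported diffeomorphism of the manifold. This is the disc theorem \cite[Chapter 8, Section 3]{Hir}, applied to smooth convex neighbourhoods of the boxes. All maps below are chosen to preserve orientation.

Let $\beta_0=(\nu-2\nu')_+$; we may assume that $\beta_0\neq0$. The open set $O$ on which the densities satisfy $\nu<2\nu'$ has $\nu'(O)\geq1/2$. Use stereographic coordinates with pole in $O$. Choose a box $Q$ whose interior contains $\Sigma\setminus O$ and satisfies $\nu'(O\cap\operatorname{int}Q)>1/4$. Choose two disjoint boxes $Q_\pm$ outside $Q$, and $\varepsilon>0$ with $\varepsilon\unif(Q_\pm)\leq\nu'$.

By (a), there are $\kappa\leq1$ with $\kappa>\beta_0(\Sigma)-\varepsilon$ and $3N$ disjoint boxes $P_j,P_j^\pm\subset\operatorname{int}Q$ such that
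$$\frac\kappa N\sum_j\unif(P_j)\leq\beta_0,\qquad\frac1{8N}\sum_{j,\pm}\unif(P_j^\pm)\leq\nu'.$$
Here $P_j\subset\{\beta_0>0\}$ and $P_j^\pm\subset O$. Take compact intervals $J'_-<J<J'_+$ in $I$, compact intervals $J_-<J_0<J_+$ in $\operatorname{int}J$, and disjoint boxes $D_1,\dots,D_N\subset D$. By (b) we can identify $J\times\overline D$ with $Q$ by a diffeomorphism which maps $J_0\times D_j$ and $J_\pm\times D_j$ affinely onto $P_j$ and $P_j^\pm$.

Choose a smooth $0\leq\beta_1\leq(\kappa/N)\sum\unif(J_0\times D_j)$ of mass larger than $\beta_0(\Sigma)-\varepsilon$, and flank it by densities $a_\pm\leq2\unif(J_\pm)$. Then $\beta_1^\pm\leq16\nu'$.

The remainder $\beta_0-\beta_1$ has a continuous density, compact support in $\operatorname{int}Q$, and mass less than $\varepsilon$. It is therefore dominated by a smooth $\beta_2$ with the last two properties. Choose a smooth positive probability density $\chi$ on $\overline D$ with $\int\beta_2(s,y)\,ds\leq\varepsilon\chi(y)$. The successive conditional distribution functions of $\chi$ define a diffeomorphism $\overline D\to[0,1]^m$ taking $\chi\,dy$ to Lebesgue measure. So there are diffeomorphisms $J'_\pm\times\overline D\to Q_\pm$ taking $\unif(J'_\pm)\otimes\chi\,dy$ to $\unif(Q_\pm)$. Flank $\beta_2$ by densities at most $2\unif(J'_\pm)$. Then $\beta_2^\pm\leq2\varepsilon\unif(Q_\pm)\leq2\nu'$.

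Finally, embed $\T$ around a great circle. By (b), this embedding can be adjusted to agree with the three chosen maps onto $Q$, $Q_-$ and $Q_+$.
\end{proof}

\section{Warped cylinders, curvature, and crossing paths}\label{cyl}

\subsection{A cylinder with a moving bump}

Fix smooth functions $F>0$ and $\varphi$ on $\R$ such that
\begin{itemize}
\item $F=e^t$ and $\varphi=t$ for $t\leq0$;
\item $F$ is a multiple of $t\log t$ and $\varphi'=3/4$ for $t\geq3$;
\item $0<F'\leq F$, $F''>0$, $3/4\leq\varphi'\leq1$ and $(e^\varphi)''>0$ everywhere.
\end{itemize}
They are obtained by interpolating $F/F'$ and $1/\varphi'$ over $[0,3]$ with slopes in $[0,1)$.

Let $\eta>0$ be a small absolute constant. The constants implicit in $O(\cdot)$ below do not depend on $\eta$ or on the parameters $A$ and $\tau$. Choose $b\in C_c^\infty((-1,1))$ and $w_0\in(0,1)$ such that
\begin{equation}\label{bump}
|b|,|b'|\leq\eta,\qquad|b''|\leq\tfrac34,\qquad b''=-\tfrac34\ \text{ on }[-w_0,w_0],
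\end{equation}
and such that $U=1+b$ satisfies
\begin{equation}\label{bump2}
U'(0)>0,\qquad U'(w)/U(w)<U'(0)/U(0)\quad\text{for }w>0.
\end{equation}
To construct $b$, take an even bump $b_0$, non-increasing on $[0,\infty)$, with $|b_0''|\leq3/4$ and $b_0''=-3/4$ near $0$. Rescale it to $\varepsilon^2b_0(\cdot/\varepsilon)$ with $\varepsilon$ small, and translate it slightly to the right. Define $v\in(0,4\eta]$ by
\begin{equation}\label{speed}
\frac v{1+v^2}=\frac{U'(0)}{U(0)}.
\end{equation}
Write $\delta=1/\log t$. Fix $t_0\geq12$ such that $\delta\leq\eta$ and $4t\leq F(t)\leq e^{2t/3}$ for $t\geq t_0$. Let $\lambda(t)\in[0,1]$ be a fixed cut-off function of $t/t_0$, equal to $0$ for $t\leq t_0$ and to $1$ for $t\geq2t_0$.

Given $A\geq1$, let $Z$ be the cylinder $\R\times(\R/\Z)$ with the metric $dt^2+f^2ds^2$, where $f=AF$. Put
$$x=s-v\int_0^t\frac{dt'}{f(t')}\in[-\tfrac12,\tfrac12]\pmod 1,\qquad z=f(t)x,\qquad w=z/t,$$
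and
$$\phi=\varphi(t)+\tfrac34\lambda(t)\,t\,b(w).$$
This function is smooth on $Z$, because $b(w)=0$ when $t\geq t_0$ and $|x|\geq1/4$. For $t\geq t_0$ we have $f'/f=(1+\delta)/t$ and $t\delta'=-\delta^2$, and
\begin{equation}\label{frame}
e_1z=(1+\delta)w-v,\quad e_2z=1,\qquad e_1w=(\delta w-v)/t,\quad e_2w=1/t.
\end{equation}

Next we define a map $\psi=(\psi_1,\dots,\psi_m)$, which is needed only for the Ricci curvature. If $n\leq4$, let $\psi=0$. If $n\geq5$, take a figure eight in the plane $\{\xi_1+\xi_2+\xi_3=0\}\subset\R^3\subset\R^m$. This curve and its double cover both have rotation number zero, so they are regularly homotopic by the Whitney--Graustein theorem \cite{Whi}. Repeating the homotopy gives a smooth family of immersions $\Gamma(l,\cdot)$, $l\geq0$, of $\R/\Z$ into this plane with $\Gamma(l+1,s)=\Gamma(l,2s)$. Consequently
$$|\partial_l^i\partial_s^j\Gamma|\leq C2^{jl}\quad(i+j\leq2),\qquad|\partial_s\Gamma|\geq C^{-1}2^l.$$
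For $t\geq t_0$ let
$$\psi=\eta^3t\,\Gamma(l(t),s),\qquad\text{where }2^{l(t)}=f(t)/(\eta t).$$
In all dimensions, put $\phi_i=\phi+\lambda\psi_i$ for $1\leq i\leq m$. Note that $\sum_i\phi_i=m\phi$.

\begin{lemma}\label{model}
We have $2/3\leq e_1\phi_i\leq1$ on $Z$. For $t\geq t_0$,
$$\nabla\phi_i=(\tfrac34,0)+O(\eta),\qquad t\Hess\phi_i=\tfrac34\diag\big(0,1+\lambda b''(w)\big)+O(\eta).$$
If $n\geq5$, there is $c>0$ independent of $A$ such that $\sum_id\phi_i(X)^2\geq c|X|^2$ for $t\geq2t_0$.
\end{lemma}
\begin{proof}
Let $t\geq t_0$. By \eqref{frame}, $e_1(tb)=b+(\delta w-v)b'$ and $e_2(tb)=b'$. On the support of $b$ we have $\delta w-v=O(\eta)$. Differentiating again and using \eqref{hess}, we obtain
$$\nabla(tb)=O(\eta),\qquad t\Hess(tb)=\diag(0,b'')+O(\eta).$$
Also $t\Hess\varphi=\frac34\diag(0,1+\delta)$. Since $l'=O(1/t)$ and $l''=O(1/t^2)$,
$$e_1\psi=O(\eta^3),\qquad e_2\psi=\eta^22^{-l}\partial_s\Gamma,\qquad t\Hess\psi=O(\eta).$$
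The derivatives of $\lambda$ contribute $O(\eta)$ to $\nabla\phi_i$ and to $t\Hess\phi_i$, because $tb$ and $\psi$ are $O(\eta t)$. This proves the two displayed formulas. The bounds on $e_1\phi_i$ follow from them and from $\phi_i=\varphi$ for $t\leq t_0$.

For $t\geq2t_0$ we have $\sum d\phi_i(X)^2=m\,d\phi(X)^2+|d\psi(X)|^2$. Let $X=(X_1,X_2)$ be a unit vector. If $|X_2|\leq1/2$, then $|d\phi(X)|\geq1/2$. Otherwise $|d\psi(X)|\geq\eta^2/(2C)-O(\eta^3)$, which is positive for small $\eta$.
\end{proof}

\subsection{From the cylinder to hyperbolic space}

For $0\leq\tau\leq1$, put $F_\tau=(1-\tau)F+\tau e^t$ and $H_i=(1-\tau)e^{\phi_i}+\tau e^t$. On $\R\times\T$ consider the metric
\begin{equation}\label{block}
h_\tau=dt^2+A^2\Big(F_\tau^2\,ds^2+\sum_{i=1}^mH_i^2\,dy_i^2\Big).
\end{equation}
Write $r=t+\log A$. If $t\leq0$ or $\tau=1$, then $h_\tau$ is the hyperbolic metric $dr^2+e^{2r}(ds^2+|dy|^2)$.

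\begin{lemma}\label{curv}
There are $C_0\geq1$, $c_0\in(0,1]$ and $r_*\geq t_0$, depending only on $n$, with the following property. Let $k(t)=1/(t^2\log t)$ for $t\geq r_*$, and $k(t)=k(r_*)$ for $t\leq r_*$. Then every $h_\tau$ satisfies $-C_0\leq K\leq-k(t)$ and $\Delta t\geq2/3$. If $n\geq5$, it also satisfies $\Ric\leq-c_0$.
\end{lemma}
\begin{proof}
The bound on $\Delta t=F_\tau'/F_\tau+\sum\partial_tH_i/H_i$ follows from Lemma \ref{model}. For $t\leq t_0$ all coefficients depend only on $t$, and the quantities \eqref{blocks} lie between two positive constants independent of $A$ and $\tau$. We choose $r_*$ so large that $k(r_*)$ is below the smaller constant.

Let $t\geq t_0$. Then $1/(t^2\log t)\leq F_\tau''/F_\tau\leq1$. Put
$$\theta=F/F_\tau\in(0,1],\qquad\mu=F_\tau'/F_\tau-F'/F\in[0,1].$$
The base $dt^2+A^2F_\tau^2ds^2$ has the orthonormal frame $e_1,\theta e_2$; denote its Hessian by $\Hess_\tau$. The quantities $\nabla H_i/H_i$ and $\Hess_\tau H_i/H_i$ are convex combinations of the corresponding quantities for $e^{\phi_i}$ and $e^t$. By Lemma \ref{model}, the third quantity in \eqref{blocks} therefore lies in $[1/3,2]$. For the second, note first that $e^{-t}\Hess_\tau e^t=\diag(1,F_\tau'/F_\tau)$ lies between $1/t$ and $1$.

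Now let $X=X_1e_1+X_2\theta e_2$ with $X_1^2+X_2^2=1$, and put $P=d\phi_i(X)$ and $Q=\theta X_2e_2\phi_i$. From \eqref{hess} and $\theta'=-\mu\theta$ we get
\begin{align*}
e^{-\phi_i}\Hess_\tau e^{\phi_i}(X,X)&=P^2+\Hess_0\phi_i(X,X)-2\mu X_1Q\\
&\quad+\Big(\mu+(1-\theta^2)\frac{F'}F\Big)(e_1\phi_i)X_2^2 .
\end{align*}
This is bounded above. For a lower bound, use $X_1=(P-Q)/e_1\phi_i$ to see that
$$-2\mu X_1Q=\frac{2\mu}{e_1\phi_i}(Q^2-PQ)\geq-\frac34P^2.$$
By Lemma \ref{model}, $t\Hess_0\phi_i(X,X)\geq\frac3{16}\theta^2X_2^2-O(\eta)$ and $P^2\geq\frac9{16}X_1^2-O(\eta)$. Hence
\begin{equation}\label{convex}
e^{-\phi_i}\Hess_\tau e^{\phi_i}(X,X)\geq\frac{P^2}4+\frac1t\Big(\frac3{16}X_2^2-O(\eta)\Big)\geq\frac{P^2}8+\frac1{8t}.
\end{equation}
Since $1/(8t)\geq1/(t^2\log t)$, the bounds on $K$ follow.

Let $n\geq5$. For $t\leq2t_0$ the Ricci bound follows from $K\leq-k(2t_0)$, so let $t\geq2t_0$. The Ricci tensor preserves the base and the lines $\R\partial_{y_i}$, and it is at most $-1/3$ on these lines. On the base,
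$$-\Ric(X,X)=F_\tau''/F_\tau+\sum_i\Hess_\tau H_i(X,X)/H_i,$$
and all terms are positive. If $\tau e^t\geq F_\tau/2$, the first term is at least $1/2$. Otherwise $\theta\geq1/2$ and $\tau e^t\leq(1-\tau)F\leq(1-\tau)e^{\phi_i}$. By \eqref{convex} and Lemma \ref{model}, the sum is then at least $\frac1{16}\sum d\phi_i(X)^2\geq c/64$.
\end{proof}

\begin{definition}
A metric of the form $dr^2+g_r$ is admissible if
$$-2C_0\leq K\leq-k(r),\qquad\Delta r\geq2/3,$$
and, when $n\geq5$, also $\Ric\leq-c_0/2$.
\end{definition}

Almost hyperbolic metrics are admissible. By the gradient estimate of Cheng and Yau \cite{CY}, there is a constant $C_H\geq1$, depending only on $n$, such that
\begin{equation}\label{CY}
|\nabla u|\leq C_Hu
\end{equation}
whenever $u$ is positive and harmonic on all of $\R^n$ for an admissible polar metric.

To fit $h_0$ into a funnel, we let $\tau$ depend on $y$. Fix a smooth function $\sigma\colon[-3,3]^m\to[0,1]$ which equals $0$ on $[-2,2]^m$ and $1$ near the boundary. For $0\leq\varepsilon\leq1$, let $h^{(\varepsilon)}$ be the metric \eqref{block} with
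$$\tau=\tau(y)=(\varepsilon+(1-\varepsilon)\sigma(y))^8.$$

\begin{lemma}\label{lateral}
If $A$ is large enough, then $h^{(\varepsilon)}$ is admissible for all $0\leq\varepsilon\leq1$.
\end{lemma}
\begin{proof}
We may assume that $t\geq0$. The formula for $\Delta r$ is unchanged. For a diagonal metric $\sum E_a^2dx_a^2$, the frame $X_a=E_a^{-1}\partial_a$ satisfies
\begin{equation}\label{bracket}
[X_a,X_b]=(X_b\log E_a)X_a-(X_a\log E_b)X_b.
\end{equation}
So each curvature component in this frame is a universal linear form in the $X_aX_b\log E_c$ plus a universal quadratic form in the $X_a\log E_c$. In our case, the derivatives which involve only the $t$ and $s$ directions are the same as for constant $\tau$, and those of first order are bounded. We estimate the derivatives which involve some $Y_j=(AH_j)^{-1}\partial_{y_j}$.

Let $E=(1-\tau)E_0+\tau e^t$, where $E_0$ is $F$ or $e^{\phi_i}$, and let $q=\partial_\tau\log E=(e^t-E_0)/E$. We have $1\leq E_0\leq E\leq e^t$ and $\partial_\tau q=-q^2$. Both $q$ and its first frame derivatives in the $t$ and $s$ directions are bounded by $Ce^t/E\leq CN$, where $N=\min\{1/\tau,e^t\}$. Since $|\partial_y\tau|\leq C\tau^{7/8}$ and $|\partial_y^2\tau|\leq C\tau^{3/4}$, we have
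$$N|\partial_y\tau|\leq Ce^{t/8},\qquad N|\partial_y^2\tau|\leq Ce^{t/4}.$$
Moreover $H_j\geq e^{2t/3}$. It follows that $Y_j\log E=(AH_j)^{-1}q\,\partial_{y_j}\tau$ and all of its first frame derivatives are at most $CA^{-1}e^{-t/2}$ in absolute value. By \eqref{bracket}, so are the derivatives $Y_jX_a\log E$.

Thus the curvature components of $h^{(\varepsilon)}$ at $(t,s,y)$ differ by at most $CA^{-1}e^{-t/2}$ from those of $h_\tau$ with $\tau$ frozen at $\tau(y)$. On the other hand, if $\log A\geq r_*+1$, then
$$k(t)-k(r)\geq k(t)-k(t+r_*+1)\geq c\,e^{-t/2}\qquad(t\geq0).$$
The claim follows from Lemma \ref{curv}.
\end{proof}

\subsection{From crossing paths to a Harnack inequality}

The Laplacian of $h_0$ is
\begin{equation}\label{split}
L+\sum_iA^{-2}e^{-2\phi_i}\partial_{y_i}^2,\qquad\text{where }L=\Delta_Z+m\langle\nabla\phi,\nabla\,\cdot\,\rangle.
\end{equation}
We study the diffusion generated by $L$ on the universal cover $\R^2$ of $Z$. Points are written in the coordinates $(r,s)$, and $r_0=\log A$ is the level $t=0$. Since $2/3\leq Lr\leq m+1$, the diffusion does not explode, and
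\begin{equation}\label{barrier}
Le^{-r/2}\leq-\tfrac1{12}e^{-r/2}.
\end{equation}
Hence the diffusion started at level $r$ ever reaches level $r-\ell$ with probability at most $e^{-\ell/2}$. The expected time integral of the function $e^{-r/2}$ along its path is at most $12$ times the initial value.

Points $s_-<s_0<s_+$ of $I$ are \emph{$d$-separated} if they are at distance at least $d$ from each other and from the endpoints of $I$.

\begin{lemma}\label{cross}
There is $c_1>0$, depending only on $n$, and for every $d>0$ there is $R(d)>0$, such that the following holds. Let $R_1\geq R(d)$ and $r_0\geq R_1+20$, and let $s_-<s_0<s_+$ be $d$-separated. With probability at least $c_1$, two independent diffusions started at $(R_1+20,s_\pm)$ have initial arcs which meet each other, lie in $\{r>R_1\}$, and avoid the segment $[R_1,r_0]\times\{s_0\}$.
\end{lemma}
\begin{proof}
\emph{The drift.} Let $t\geq2t_0$ and $|x|\leq1/2$, and put $\kappa=3m/4$. By \eqref{frame},
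\begin{align*}
G_1&:=m\,e_1\phi=\kappa\big(U+(\delta w-v)U'\big),\\
G_2&:=m(e_2\phi-ve_1\phi)=\kappa\big((1+v^2)U'-vU-v\delta wU'\big).
\end{align*}
These are smooth functions of $(w,\delta)$. Since $\Delta_Zx=0$, we have $Lx=G_2/f$. By \eqref{speed}, $G_2$ vanishes at $w=0$. By \eqref{bump2} and \eqref{speed}, $G_2(w,0)$ is negative for $w>0$. It equals $-\kappa v$ for $w\geq1$, and has negative derivative at $w=0$. Also $|G_2(w,\delta)-G_2(w,0)|\leq C\delta\min\{|w|,1\}$. So there is $c>0$ such that, for large $t$,
\begin{equation}\label{drift}
Lx\leq-c\min\{w,1\}/f(t)\qquad\text{when }0\leq x\leq1/2.
\end{equation}

Now let $|w|\leq w_0$. Here $\partial_wG_2=\kappa(-\frac34+O(\eta))$ by \eqref{bump}. Therefore
\begin{equation}\label{linear}
Lt=G_1+\frac{1+\delta}t=\kappa\big(1+O(\eta)\big),\qquad Lz=G_3w+O(1/t),
\end{equation}
where
$$G_3=G_2/w+(1+\delta)G_1=\kappa\big(\tfrac14+O(\eta)\big).$$
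Thus the drift separates nearby paths at a rate close to $t^{1/4}$, which is slower than the rate $t^{1/2}$ of the noise. For $\alpha\in\{3/4,2\}$, \eqref{linear} gives
$$L(z^2t^{-\alpha})=\kappa\big(\tfrac12-\alpha+O(\eta)\big)z^2t^{-\alpha-1}+O(t^{-\alpha})\leq Ct^{-\alpha}.$$
Since $Lt^{-1}\leq-t^{-2}/2$ and $Lt^{1/4}\geq t^{-3/4}/8$, there is $C'$ such that
\begin{equation}\label{lyap}
L(w^2+C'/t)\leq0,\qquad L(z^2t^{-3/4}-C't^{1/4})\leq0.
\end{equation}
Fix $t_1\geq4t_0$, depending only on $n$, such that \eqref{drift} holds for $t\geq t_1/2$, $e^{-t_1/4}\leq1/100$, and $2C'/t_1\leq w_0^2/100$. Put $\Lambda=10\sqrt{C'}$.

\emph{Gathering.} Follow one of the two diffusions. It reaches $r=R_1$ with probability at most $e^{-10}$. On $\{r\geq R_1,\ t\leq t_1\}$ we have $1/f\leq e^{t_1-r}$, and hence $|\nabla s|^2+|Ls|\leq Ce^{-r/2}$. Suppose that $R(d)$ is large. By \eqref{barrier} and Doob's inequality, $s$ moves by $d/2$ before the path leaves this strip with probability at most $1/100$. Also $|x-s|\leq d/2$ at $t=t_1$. Outside these two events, the path thus arrives at $t=t_1$ with $0\leq x\leq1/100$, and has not met the segment. Afterwards it returns to $t=t_1/2$ with probability at most $1/100$. We stop it if it does.

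Run the path from $t=t_1$ until $w\leq w_0/10$ or $x=1/2$. By \eqref{drift}, $x$ is a non-negative supermartingale during this phase, and the time integral of $1/f$ has finite expectation. Along almost every path $t$ grows at most linearly in time. Since
$$\int^\infty\frac{dt}{t\log t}=\infty,$$
the phase ends almost surely. It ends at $x=1/2$ with probability at most $2/100$.

From a point with $0\leq w\leq w_0/10$, the path reaches $|w|=w_0$ with probability at most $2/100$, by the first inequality in \eqref{lyap}. Let $T$ be larger than the value of $t$ at this point, and stop the path when $t=T$ or $|w|=w_0$. By the second inequality in \eqref{lyap}, the expected final value of $z^2t^{-3/4}$ is at most its initial value plus $C'T^{1/4}$. So the probability of ending at $t=T$ with $|z|>\Lambda\sqrt T$ has upper limit at most $1/100$ as $T\to\infty$.

We add up these bounds. For all large $T$, with probability at least $1/2$, the path reaches the set $\{t=T,\ |z|\leq\Lambda\sqrt T\}$ without meeting the line $r=R_1$ or the segment. Here $z$ is defined by the same lift of $x$ for both diffusions.

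\emph{Crossing.} Put $\xi=t/T$ and $\zeta=z/\sqrt T$. In these coordinates, on $|w|\leq w_0$,
$$TL=T^{-1}\partial_\xi^2+2T^{-1/2}(e_1z)\partial_\xi\partial_\zeta+|\nabla z|^2\partial_\zeta^2+(Lt)\partial_\xi+\sqrt T(Lz)\partial_\zeta.$$
By \eqref{frame} and \eqref{linear}, as $T\to\infty$ the coefficients converge locally uniformly on $\{\xi>0\}$ to those of
$$(1+v^2)\partial_\zeta^2+G_1(0,0)\partial_\xi+G_3(0,0)\frac\zeta\xi\,\partial_\zeta .$$
The rescaled diffusions therefore converge in law whenever their starting points converge; see \cite[Section 11.1]{SV}. In the limit, $\xi$ increases at constant speed, and $\zeta$ is a non-degenerate Gaussian diffusion, whose law has full support.

By compactness of $[-\Lambda,\Lambda]$, there is thus $c'=c'(n)>0$ with the following property. Let $T$ be large, let $|\zeta_0|\leq\Lambda$, and choose either sign. With probability at least $c'$, the rescaled path from $(1,\zeta_0)$ follows the polygon with vertices $(1,\zeta_0)$, $(2,\pm1)$, $(3,\mp1)$ to within $1/10$. Two paths which do so with opposite signs must meet, since they follow the two diagonals of a rectangle. By the Markov property and independence, we may take $c_1=(c'/2)^2$.
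\end{proof}

\begin{proposition}\label{three}
There is $C_1$, depending only on $n$, with the following property. Let $R_1,r_0,s_0,s_\pm$ be as in Lemma \ref{cross}. Let $V,W\geq0$ be smooth functions on $\{r\geq R_1\}\subset Z$ with $LW\leq-|LV|$ and $|\partial_rV|\leq C_HV$. Then
\begin{align*}
V(r_0,s_0)&\leq C_1\sum_\pm(V+W)(R_1+20,s_\pm)+W(r_0,s_0)\\
&\quad+e^{-(r_0-R_1)/2}\max_sV(R_1,s).
\end{align*}
\end{proposition}
\begin{proof}
Let $S=\sum_\pm(V+W)(R_1+20,s_\pm)$. Along each of the two diffusions of Lemma \ref{cross}, $V+W$ is a non-negative supermartingale. It therefore exceeds $4S/c_1$ with probability at most $c_1/4$. Hence there is a curve in $\{r>R_1\}\subset\R^2$ which joins the points $(R_1+20,s_\pm)$, avoids $[R_1,r_0]\times\{s_0\}$, and along which $V\leq4S/c_1$. Extend it by the segments $[R_1,R_1+20]\times\{s_\pm\}$. On the extended curve $V\leq C_1S$, where $C_1=4/c_1+e^{20C_H}$.

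This curve separates $(R_1,s_0)$, and hence $(r_0,s_0)$, from infinity in the half-plane $\{r\geq R_1\}$. So $(r_0,s_0)$ lies in a bounded domain whose boundary is contained in the union of the curve and the line $r=R_1$. By \eqref{barrier}, the function
$$V-W-e^{-(r-R_1)/2}\max_sV(R_1,s)$$
is $L$-subharmonic. It is at most $C_1S$ on the boundary of the domain, and the maximum principle completes the proof.
\end{proof}

\subsection{Connecting the cylinders}

\begin{theorem}\label{extend}
There is $C_*$, depending only on $n$, with the following property. Let $g$ be an admissible polar metric which is a funnel beyond $R$, and let $p,q\in B_R$. Then there are $R'\geq R+1$ and an admissible polar metric $g'$, equal to $g$ on $B_R$ and a funnel beyond $R'$, such that
$$u(p)\leq C_*u(q)$$
for every positive $g'$-harmonic function $u$ on $B_{R'}$.
\end{theorem}
\begin{proof}
\emph{Step 1: the metrics.} Write $g_r=e^{2r}\gamma$ for $r\geq R$. By Lemma \ref{poisson}, there is a sequence of radii $r'\to\infty$ along which the densities of the harmonic measures of $B_{r'}$ seen from $p$ and from $q$ converge uniformly. Let $\nu_p$ and $\nu_q$ be the limit measures. Lemma \ref{boxes} gives $\T\subset\Sigma$ and flanked densities with
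\begin{equation}\label{dom}
\nu_p\leq\beta_1+\beta_2+2\nu_q,\qquad\beta_1^\pm,\ \beta_2^\pm\leq16\nu_q .
\end{equation}
Choose a metric $\hat\gamma$ on $\Sigma$ which equals $ds^2+|dy|^2$ on $\T$. Take $\ell$ and the path $\gamma(\cdot)$ from Lemma \ref{funnel}(1).

For $r'$ in our sequence, put
$$R_1=r'+\ell,\qquad r_0=R_1^2,\qquad A=e^{r_0}.$$
For $0\leq\varepsilon\leq1$, define $g^{(\varepsilon)}$ to be $g$ on $B_{r'}$, to be $h^{(\varepsilon)}$ on $[R_1,\infty)\times\T$, and to be $dr^2+e^{2r}\gamma(r-r')$ elsewhere. These pieces fit together smoothly. For large $r'$, all the $g^{(\varepsilon)}$ are admissible by Lemmas \ref{funnel} and \ref{lateral}.

In Steps 2 and 3, $u$ is a positive $g^{(0)}$-harmonic function on $\R^n$ with $u(q)=1$. Constants $C$ are independent of $u$ and $r'$, and $o(1)$ tends to zero as $r'\to\infty$, uniformly in $u$. By \eqref{CY},
\begin{equation}\label{growth}
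u\leq Ce^{C_Hr}.
\end{equation}

\emph{Step 2: averages over spheres.} For a measure $\beta$ on $\Sigma$, write $u_\beta(r)=\int u(r,\cdot)\,d\beta$, and write $u_1$ when $\beta=\vol_\gamma$. Let $J(r)$ be the density of $\vol_{g_r}$ with respect to $\vol_\gamma$, where $g_r$ now denotes the cross-section of $g^{(0)}$. The equation for $u$ reads $\partial_r(J\partial_ru)=-J\Delta_{g_r}u$. Fix a measure $\beta=\rho\vol_\gamma$ with $\rho$ smooth. Integrating the equation in $r$, and then integrating by parts on $\Sigma$, gives
$$u_\beta'(r)=\int_\Sigma\rho\,\frac{J(R)}{J(r)}\,\partial_ru(R,\cdot)\,d\!\vol_\gamma-\int_R^r\!\int_\Sigma u(t,\cdot)\,\Delta_{g_t}\Big(\frac\rho{J(r)}\Big)\,d\!\vol_{g_t}dt .$$
For $R\leq r\leq r_0$, the metrics $e^{-2r}g_r$ belong to a fixed compact family. Therefore
\begin{align*}
|u_\beta'(r)|&\leq Ce^{-(n-1)r}\Big(1+\int_R^re^{(n-3)t}u_1(t)\,dt\Big)\\
&\leq Ce^{-r}\Big(1+\max_{[R,r]}u_1\Big).
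\end{align*}
We apply this first with $\rho=1$ and use Gronwall's inequality, and then apply it with general $\rho$. The result is
\begin{equation}\label{average}
u_1\leq C\ \text{ on }[R,r_0],\qquad u_\beta=u_\beta(r')+o(1)\ \text{ on }[r',r_0].
\end{equation}
The first bound and the choice of the radii $r'$ also give
\begin{equation}\label{represent}
u_{\nu_p}(r')=u(p)+o(1),\qquad u_{\nu_q}(r')=1+o(1).
\end{equation}

\emph{Step 3: reduction to the cylinder.} Let $\beta$ be $\beta_1$ or $\beta_2$, with flanking densities $a_\pm$. Let $s_0$ lie in the projection of $\operatorname{supp}\beta$ to $I$. On $\{r\geq R_1\}\subset Z$ define
\begin{align*}
V(r,s)&=\int_Du(r,s,y)\,\beta(s_0,y)\,dy,\\
\hat V(r,s)&=\int_{[-\pi/2,\pi/2]^m}u(r,s,y)\prod_i\cos y_i\,dy .
\end{align*}
By \eqref{CY}, $|\partial_rV|\leq C_HV$. Over $[-2,2]^m$ the metric is $h_0$, and $A^{-2}e^{-2\phi_i}\leq e^{-4r/3}$. We use \eqref{split} and integrate by parts in $y$ to obtain
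$$|LV|\leq Ce^{-4r/3}\hat V,\qquad L\hat V\leq me^{-4r/3}\hat V.$$
In the second inequality we have dropped the boundary terms, which are negative because $u>0$.

Put $\vartheta=1/(C_H+1)$ and $W=\hat V^{1-\vartheta}(e^{-r/2})^{\vartheta}$. By concavity of the geometric mean and \eqref{barrier}, for large $r'$ we have
$$LW\leq\big(me^{-4r/3}-\vartheta/12\big)W\leq-\vartheta W/24 .$$
By \eqref{growth}, $\hat V=(\hat Ve^{r/2})^\vartheta W\leq Ce^rW$. Hence $|LV|\leq Ce^{-r/3}W\leq-LW$ for large $r'$.

There is a fixed $d>0$ such that all triples $s_-,s_0,s_+$ with $s_\pm\in\operatorname{supp}a_\pm$ are $d$-separated. So Proposition \ref{three} applies to all of them once $r'$ is large. Multiply its conclusion by $a_-(s_-)a_+(s_+)$, and integrate over $s_-$, $s_+$ and $s_0$. The terms containing $W$ contribute $o(1)$, by \eqref{average} and the bound $W\leq e^{-\vartheta R_1/2}(1+\hat V)$. The last term is $o(1)$, by \eqref{growth} and $r_0=R_1^2$. Thus
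$$u_\beta(r_0)\leq C_1\big(u_{\beta^-}+u_{\beta^+}\big)(R_1+20)+o(1).$$
By \eqref{average}, all three averages may be taken at $r'$ instead. Then \eqref{dom} and \eqref{represent} give $u_\beta(r')\leq32C_1+o(1)$, and hence
$$u(p)\leq64C_1+2+o(1).$$
Fix $r'$ so large that $u(p)\leq64C_1+3$ for all such $u$. Put $C_*=64C_1+4$.

\emph{Step 4: returning to a funnel.} We claim that for some integer $j>r'$, every positive $g^{(1/j)}$-harmonic function on $B_j$ satisfies $u(p)\leq C_*u(q)$. Otherwise there are such functions $u_j$ with $u_j(q)=1$ and $u_j(p)>C_*$. The metrics $g^{(1/j)}$ converge smoothly to $g^{(0)}$ on compact sets. By the Harnack inequality and interior estimates, a subsequence of $(u_j)$ converges to a positive $g^{(0)}$-harmonic function on $\R^n$ with $u(q)=1$ and $u(p)\geq C_*$. This contradicts Step 3.

Fix such a $j$. In $g^{(1/j)}$ the function $\tau(y)$ is positive. The functions $Fe^{-t}$ and $e^{\phi_i-t}$ tend to $0$ together with their coordinate derivatives of order at most two. Indeed, $\phi_i\leq4t/5+C$, and the derivatives of $\phi_i$ grow at most polynomially. So the hypothesis of Lemma \ref{funnel}(2) holds, with a limit metric equal to $\tau(y)^2\hat\gamma$ on $\T$ and to $\hat\gamma$ elsewhere. Applying that lemma outside $B_j$ gives $g'$.
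\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{funnel}(2), the hyperbolic metric can be modified to an admissible polar metric which is a funnel beyond some radius. Enumerate the ordered pairs from a countable dense subset of $\R^n$. Apply Theorem \ref{extend} to each pair in turn, first increasing $R$ so that $B_R$ contains the pair. The metrics stabilise on every compact set. Their limit is an admissible polar metric, so it defines a Cartan--Hadamard manifold $M$ satisfying (1) and the Ricci bound in (2). For $u\in W^{1,1}(M)$ of bounded support,
$$\frac23\int_M|u|\leq\int_M|u|\,\Delta r=-\int_M\langle\nabla|u|,\nabla r\rangle\leq\int_M|\nabla u|,$$
which is $(S_{1,1})$.

By construction, every positive harmonic function $u$ on $M$ satisfies $\sup u\leq C_*\inf u$. Apply this to $u-\inf u+\varepsilon$ and let $\varepsilon\to0$. It follows that $u$ is constant.
\end{proof}

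\section{From $(S_{1,1}^\varrho)$ to the Dirichlet problem at infinity}

\begin{proposition}\label{asym}
Let $M$ be a Cartan--Hadamard manifold of bounded curvature satisfying $(S^\varrho_{1,1})$ with $\varrho(t)=(1+t)^a$, where $0\leq a<1$. Let $\Theta$ be a bounded Lipschitz function with $|\nabla\Theta|\leq\omega(r)$, where $\omega$ is positive and non-increasing, and
\begin{equation}\label{integral}
\int_1^\infty t^{2a/(1-a)}\omega(t)\,dt<\infty .
\end{equation}
Then for every $1<p<\infty$ there is a $p$-harmonic function $u$ on $M$ with $u-\Theta\to0$ at infinity.
\end{proposition}
\begin{proof}
For large $R$, let $u=u_R$ be the $p$-harmonic function on $B_{4R}$ with boundary values $\Theta$. It is continuous up to the boundary, and $|u|\leq\sup|\Theta|$. Constants below are independent of $R$. For $\lambda\geq0$ let $w_\lambda=(u-\Theta-\lambda)_+$, extended by zero to $M$.

Let $\xi\geq0$ be Lipschitz, and let $E=\{w_\lambda>0\}$. Testing the equation with $\xi^pw_\lambda$ and using H\"older's inequality gives
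$$\|\xi\nabla u\|_{L^p(E)}\leq\|\xi\nabla\Theta\|_{L^p(E)}+p\|w_\lambda\nabla\xi\|_{L^p}.$$
Applying $(S^\varrho_{1,1})$ to $(\xi w_\lambda)^p$ gives $\|\xi w_\lambda\|_{L^p}\leq CR^a\|\nabla(\xi w_\lambda)\|_{L^p}$. So, for $\ell=CR^a$ with a suitable $C$,
\begin{equation}\label{cacc}
\int\xi^pw_\lambda^p\leq\frac{\ell^p}4\int_{\{w_\lambda>0\}}\big(\xi^p|\nabla\Theta|^p+w_\lambda^p|\nabla\xi|^p\big).
\end{equation}
By volume comparison, $\vol B_t\leq e^{C_2t}$ for $t\geq1$. For a small constant $\varepsilon>0$, put $\rho=\varepsilon R^{1-a}$ and $h=\ell\,\omega(\rho)$. Then
\begin{equation}\label{level}
\ell|\nabla\Theta|\leq h\leq w_\lambda\qquad\text{on }\{w_{\lambda+h}>0\}\setminus B_\rho .
\end{equation}

We first raise the level. With $\xi=1$, \eqref{cacc} and \eqref{level} give
$$\int w_{\lambda+h}^p\leq\frac14\int w_\lambda^p+C\ell^pe^{C_2\rho}.$$
Since $\int w_0^p\leq Ce^{4C_2R}$, there is an integer $N\leq CR$ with $\int w_{Nh}^p\leq C\ell^pe^{C_2\rho}$.

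We then raise the level and the radius together. Let $t\geq R/4\geq\rho$, and let $\xi$ increase linearly in $r$ from $0$ at $r=t$ to $1$ at $r=t+\ell$. Now \eqref{cacc} and \eqref{level} give
$$\int_{\{r\geq t+\ell\}}w_{\lambda+h}^p\leq\frac12\int_{\{r\geq t\}}w_\lambda^p .$$
Iterate this $N'=\lfloor R/(4\ell)\rfloor$ times, starting from $t=R/4$ and $\lambda=Nh$. If $\varepsilon$ is small enough, we obtain
$$\int_{\{r\geq R/2\}}w_{(N+N')h}^p\leq C\ell^p2^{-N'}e^{C_2\rho}\leq Ce^{-cR^{1-a}}.$$

The unit balls of $M$ are uniformly bi-Lipschitz to the Euclidean unit ball. Hence $u-\Theta$ is uniformly H\"older continuous on $B_{3R}$; see \cite[Theorem 6.6]{HKM}. The last integral bound therefore gives a pointwise bound of the same form on $\{R\leq r\leq2R\}$, with a smaller $c$. Repeating the argument for $-u$, we conclude that on this annulus
$$|u_R-\Theta|\leq e(R):=CR^{1+a}\omega(\varepsilon R^{1-a})+Ce^{-cR^{1-a}}.$$
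By \eqref{integral}, $\sum_je(2^j)<\infty$.

On $\partial B_{4R}$ we have $|u_{2R}-u_R|=|u_{2R}-\Theta|\leq e(2R)$. By the comparison principle, $|u_{2R}-u_R|\leq e(2R)$ throughout $B_{4R}$. Thus $u_{2^j}$ converges locally uniformly to a $p$-harmonic function $u$ on $M$. For large $j$ it satisfies $|u-\Theta|\leq\sum_{i\geq j}e(2^i)$ on $\{2^j\leq r\leq2^{j+1}\}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
In case (1), let $G(r)=r(\log r)^{c'}$ with $1<c'<c$, and let $a=0$. In case (2), let $G(r)=r^\alpha$. In both cases $K\leq-G''/G<0$ for large $r$. By Sturm comparison, every normal Jacobi field along a ray from $o$ which vanishes at $o$ and has unit initial derivative has length at least $G(r)/C$ for large $r$.

Identify $\partial M$ with the unit sphere of $T_oM$. Given a Lipschitz function on it, let $\Theta$ be its radial extension, cut off near $o$. Then $|\nabla\Theta|\leq C/G(r)$ for large $r$, and our assumptions give \eqref{integral}. So Proposition \ref{asym} solves the Dirichlet problem at infinity for Lipschitz data. The case of continuous data follows by uniform approximation and the comparison principle.
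\end{proof}

\end{document}
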